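# Quasi-periodic solutions of resonant nonlinear Schrödinger equations on arbitrary sets of modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small time quasi-periodic solutions of the nonlinear Schrödinger equation on $\mathbb T^d$ which are concentrated on an arbitrary prescribed finite set of Fourier modes. No genericity condition, external parameter or translation invariance is needed. The leading nonlinearity $|u|^{2p}u$ may have any odd $p$ and, for a given number of modes, any sufficiently large $p$.

**Contents**

1. Introduction and statement of the Theorem
2. The hierarchical normal form
3. Extraction of parameters
4. The Green's function estimates
5. The Newton scheme
6. Proof of the Theorem

## 1. Introduction and statement of the Theorem

This paper concerns the nonlinear Schrödinger equation (NLS)

$$i\partial_tu=-\Delta u+|u|^{2p}u+H(x,u,\bar u),\qquad x\in\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d,\tag{1.1}$$

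where $p\ge1$ is an integer and

$$H(x,u,\bar u)=\sum_{m\ge1}\alpha_m(x)|u|^{2p+2m}u .$$

The $\alpha_m$ are real on $\mathbb T^d$. They extend holomorphically to a fixed strip, where $|\alpha_m|\le C^m$. The equation is energy supercritical when $p(d-2)>2$.

Fix $b\ge2$ and a set $S=\{j_1,\dots,j_b\}$ of distinct points of $\mathbb Z^d$. The linear equation has the periodic solutions

$$u^{(0)}(t,x)=\sum_{k=1}^ba_ke^{-ij_k^2t}e^{ij_k\cdot x}.$$

Wang [W] proved that for most small $a=(a_1,\dots,a_b)$ they bifurcate to quasi-periodic solutions of (1.1), under four hypotheses:

- $S$ satisfies a list of algebraic genericity conditions;
- the numbers $j_k^2$ satisfy no short integer relation;
- $b>C_pd$, if $p>1$;
- $H$ is a polynomial.

We ask what can be said with none of these hypotheses.

### 1.1 The main result

For a function $f$ on $\mathbb T^b\times\mathbb T^d$, or on $\mathbb T^b$, define the Gevrey norm

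$$\|f\|_G=\sum_{(n,j)}e^{(|n|+|j|)^{1/3}}|\hat f(n,j)| .$$

It is an algebra norm. In sect. 2 we define a number $p_0(b)$, which depends only on $b$. Our only assumption is

$$p\text{ is odd,}\qquad\text{or}\qquad p\ge p_0(b),\qquad\text{or}\qquad d=1.\tag{$\natural$}$$

**Theorem.** *Assume $(\natural)$. Let $j_1,\dots,j_b$ be any distinct points of $\mathbb Z^d$ and let $0<\eta<1$. There are a box $\mathcal B\subset(0,1]^b$ with non-empty interior and $\delta_0>0$ with the following property. For every $\delta\in(0,\delta_0)$ there is a compact set $\mathcal G\subset\delta\mathcal B$ with*

$$\operatorname{meas}\mathcal G\ge(1-\eta)\operatorname{meas}(\delta\mathcal B),$$

*such that for all $a\in\mathcal G$ the equation (1.1) has a quasi-periodic solution*

$$u(t,x)=\sum_{k=1}^ba_k\big(1+\rho_k(\omega t)\big)e^{-i\omega_kt}e^{ij_k\cdot x}+R(\omega t,x),$$

$$\|\rho_k\|_G\le\eta,\qquad\|R\|_G\le\eta\min_ka_k .$$

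*The vector $\omega\in\mathbb R^b$ is Diophantine, $\omega_k=j_k^2+\mathcal O(\delta^{2p})$, and the map $a\mapsto\omega$ is bi-Lipschitz on $\mathcal G$.*

### 1.2 About the Theorem

The set $S$ may be as resonant as one likes: three corners of a rectangle, all lattice points on a sphere, or all lattice points in a ball. Every prescribed mode is excited, and the remainder $R$ is small compared with the weakest one. Since $\mathcal B$ does not depend on $\delta$, the set $\mathcal G$ occupies a fixed positive proportion of $(0,\delta]^b$ as $\delta\to0$. On $\mathcal B$ the amplitudes are ordered, $a_1\gg\dots\gg a_b$. Any numbering of $S$ may be used.

For the sets that it covers, [W] gives more: relative measure close to $1$ in the whole cube $(0,\delta]^b$, and a remainder $o(\delta^2)$. That conclusion is false for general $S$, and $\mathcal B$ has to depend on $\eta$. The reason is the familiar creation of new modes by resonances, cf. [CF].

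**Proposition 1.1.** *Suppose that there are $j\notin S$ and $l_0,\dots,l_{2p}\in S$ with $j=\sum(-1)^il_i$ and $j^2=\sum(-1)^il_i^2$. Given $c\in(0,1)$ and $C>0$, there are $\eta,\delta_0>0$ with the following property. If $\delta<\delta_0$, $a\in[c\delta,\delta]^b$ and $|\omega_k-j_k^2|\le C\delta^{2p}$, then no solution of (1.1) stays for all time within $\eta\delta$ of $\sum a_ke^{-i\omega_kt}e^{ij_k\cdot x}$, in the $\ell^1$ norm of the Fourier coefficients.*

One would like to have the Theorem without $(\natural)$, and we do not achieve this. For $d\ge2$ and each $b$, finitely many even values of $p$ are left open. The point where the argument stops is indicated at the end of sect. 2.

### 1.3 Earlier work

For equations with external parameters see [B1, B2, EK, BB]. Without parameters, the cubic NLS was treated in [KP] for $d=1$, in [B1, GXY, GX] for $d=2$, and in [PP1, PP2] for all $d$. General $p$ is treated in [W] and, for translation invariant equations, in [PP3], which also proves reducibility.

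To our knowledge, all previous results in $d\ge2$ that allow arbitrarily many frequencies require $S$ to be generic or admissible. The Theorem is thus new already for the cubic NLS on $\mathbb T^2$ with $H=0$. Arbitrary sets of modes, even infinite ones, are known to be possible when $d=p=1$, see [BP]. In that case the resonant normal form is integrable.

### 1.4 The method

For general $S$ the torus carrying $u^{(0)}$ is not invariant even for the resonant normal form. The linearized operator need not split into finite blocks either. We therefore introduce the modes one at a time.

Near the plane wave $j_1$, a normal form leaves a quartic Hamiltonian in the other modes. Near the plane wave $j_2$ of this Hamiltonian we repeat the procedure, and so on. Each step changes the coefficients in a way that depends on the geometry of $S$, and one must show that no divisor ever vanishes. The key observation, in sect. 2, is that the procedure preserves a $2$-adic structure. The self-interaction of each mode is odd, the other frequency shifts are multiples of $4$, and the couplings are even. This gives the twist and the non-resonance conditions for every $S$.

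Congruences were applied to the matrices of generic sets in [PP1] and, for $p=1$, in [W]. Normal forms near a plane wave appear in [FGL]. Modes are added successively, with a KAM theorem at each stage, in [BBi, BGR, BP].

Sects. 4 and 5 contain a Newton scheme suited to the resulting normal form. It follows the pattern of [P], but keeps the angle-dependent $z\bar z$ terms in the normal form. This idea goes back to Bourgain, see [Y]. The variant in which the $zz$ terms are removed is that of [HSSY] in finite dimensions. The Green's function estimate is a version of the multi-scale analysis of [B2, BB]. The only non-elementary result that we quote is Bourgain's separation lemma, Lemma 4.1.

*Notations*

– We set $q=p+1$. On lattices, $j^2=j\cdot j$, while $|\cdot|$ is the $\ell^1$ norm and $|\cdot|_\infty$ is the sup norm.

– For $E\subset\mathbb Z^d$ and $0\le\kappa\le1$, the space $\ell_\kappa(E)$ has the norm $\|w\|_\kappa=\sum_{j\in E}e^{\kappa|j|}|w_j|$. In statements on holomorphy, $w$ and $\bar w$ are independent variables.

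– We write $[F,G]=\sum_j(\partial_{w_j}F\,\partial_{\bar w_j}G-\partial_{\bar w_j}F\,\partial_{w_j}G)$. If some modes are in polar coordinates $\sqrt I e^{-i\varphi}$, the Poisson bracket is
$$\{F,G\}=\partial_\varphi F\cdot\partial_IG-\partial_IF\cdot\partial_\varphi G-i[F,G].$$
The flow of $G$ is given by $\dot F=\{F,G\}$.

## 2. The hierarchical normal form

### 2.1 Basic notions

A monomial $w_{k_1}\cdots w_{k_h}\bar w_{l_1}\cdots\bar w_{l_{h'}}$ has *momentum* $\sum k_i-\sum l_i$. It is *resonant* if $h=h'$, its momentum is zero and $\sum k_i^2=\sum l_i^2$.

If $w_jw_k\bar w_l\bar w_m$ is resonant, then either $\{j,k\}=\{l,m\}$, or the four points are distinct and form a rectangle with diagonals $jk$ and $lm$. We denote the rectangle by $(jk|lm)$, an ordered pair of unordered pairs.

Consider a polynomial with bounded coefficients whose monomials all have the same momentum. By the convolution inequality, its vector field is bounded on bounded subsets of $\ell_\kappa$, uniformly in $0\le\kappa\le1$. This justifies all the flows in this section.

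### 2.2 Elimination of one mode

Let $Z$ be a real homogeneous polynomial of degree $2h\ge4$ on $\ell_0(E)$. Assume that its monomials are resonant and that their coefficients take finitely many real values. Fix $o\in E$, called the *pivot*. Put $w_o=\sqrt Ie^{-i\varphi}$, and let $w$ now denote the other variables.

Resonance is unchanged when all indices are translated by $-o$. So a resonant monomial that contains some $w_j$ with $j\ne o$ also contains some $\bar w_k$ with $k\neq o$, and conversely. It follows that

$$\begin{aligned}Z={}&\frac ch I^h+I^{h-1}\sum_j\mu_j|w_j|^2+I^{h-3/2}\big(e^{i\varphi}F+e^{-i\varphi}\bar F\big)\\&+I^{h-2}\big(Z_4+e^{2i\varphi}F'+e^{-2i\varphi}\bar F'\big)+\mathcal O(w^5).\end{aligned}\tag{2.1}$$

Here $F$ is a combination of the monomials $w_jw_k\bar w_l$ such that $(jk|lo)$ is a rectangle. The polynomial $Z_4$ is resonant and quartic, and the monomials of $F'$ have the form $w_jw_kw_l\bar w_m$.

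We call the pivot *non-resonant* if, for all indices,

$$D(jk|l):=\mu_j+\mu_k-\mu_l-c\ne0,\qquad\mu_j+\mu_k+\mu_l-\mu_m-2c\ne0.\tag{2.2}$$

In that case let $F^\sharp$ be obtained from $F$ by dividing the coefficient of $w_jw_k\bar w_l$ by $D(jk|l)$. Define

$$Z^+=\Pi\Big(Z_4-\tfrac12[F,\bar F^\sharp]-\tfrac12[F^\sharp,\bar F]\Big),\tag{2.3}$$

where $\Pi$ keeps the monomials $w_jw_k\bar w_l\bar w_m$ with $\mu_j+\mu_k=\mu_l+\mu_m$.

In these brackets the contracted index is determined by momentum. Each coefficient is therefore a sum of terms whose number is bounded by an absolute constant. Thus $Z^+$ is again resonant, with finitely many real coefficient values.

**Lemma 2.1.** *Assume (2.2). Let $w$ range over a fixed bounded subset of $\ell_\kappa(E\setminus\{o\})$, and let $|\operatorname{Im}\varphi|<1$, $|I-A|<2$. For large $A$ there is a real holomorphic symplectic map*

$$\Phi(I,\varphi,w)=(\sqrt Ie^{-i\varphi},w)+\mathcal O(A^{-1/2})$$

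*such that*

$$Z\circ\Phi=\frac chI^h+I^{h-1}\sum_j\mu_j|w_j|^2+I^{h-2}\big(Z^+(w)+\mathcal O(A^{-1/2})\big).$$

*If a form $\sum_{j\in E}\beta_j|w_j|^2$ commutes with every monomial of $Z$, then $\Phi$ preserves it, and its restriction to $E\setminus\{o\}$ commutes with every monomial of $Z^+$.*

*Proof.* Let $Z_2$ be the sum of the first two terms in (2.1) and let $Z_3$ be the third. Put

$$\chi_3=iI^{-1/2}\big(e^{i\varphi}F^\sharp-e^{-i\varphi}\bar F^\sharp\big).$$

Then $\{\chi_3,Z_2\}=Z_3+\mathcal O(w^5)$. So the time one map of $\chi_3$ removes $Z_3$ and adds $\frac12\{Z_3,\chi_3\}+\mathcal O(w^5)$. The quartic part of this bracket is

$$\tfrac12I^{h-2}\big[e^{i\varphi}F+e^{-i\varphi}\bar F,\ e^{i\varphi}F^\sharp-e^{-i\varphi}\bar F^\sharp\big].$$

Its mean in $\varphi$ gives the two brackets in (2.3). The rest has the same form as $e^{2i\varphi}F'$ and its conjugate.

Next we remove the quartic terms containing $e^{\pm2i\varphi}$ and those discarded by $\Pi$. We use the flow of a function $\chi_4$, which is $I^{-1}$ times a quartic polynomial in $w$ with coefficients depending on $\varphi$. The divisors are non-zero by (2.2) and the definition of $\Pi$. They take finitely many values, so $\chi_4$ has bounded coefficients.

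Let $\Phi$ be the composition of the two flows with the polar map. In the variables $(I/A,\varphi,w/\sqrt A)$ the construction does not depend on $A$. Hence the remainder is $A^h\,\mathcal O(\|w/\sqrt A\|^5)$. The flows move $w$ and $I$ by $\mathcal O(A^{-1/2})$ and $\varphi$ by $\mathcal O(A^{-3/2})$.

Finally, a diagonal form which commutes with the monomials of $Z$ commutes with $I$ and with the monomials of all brackets used above. This gives the last assertion. $\square$

### 2.3 The 2-adic structure

Let $\mathcal R$ be the ring of rational numbers with odd denominator. The elements of $1+2\mathcal R$ are units of $\mathcal R$.

**Definition.** A real quartic Hamiltonian on $\ell_0(E)$ is *dyadic* if it has the form

$$Y=-\frac12\sum_j|w_j|^4+\sum_{\{j,k\},\,j\ne k}v(j,k)|w_j|^2|w_k|^2+\sum_{(jk|lm)}v(jk|lm)\,w_jw_k\bar w_l\bar w_m,\tag{2.4}$$

where the coefficients take finitely many values, $v(j,k)\in4\mathcal R$ and $v(jk|lm)\in2\mathcal R$.

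**Lemma 2.2.** *If $Y$ is dyadic, then every pivot is non-resonant and $Y^+$ is dyadic.*

*Proof.* Here $h=2$, $c=-1$ and $\mu_j=v(o,j)\in4\mathcal R$. The two expressions in (2.2) lie in $1+4\mathcal R$ and $2+4\mathcal R$ respectively, so they do not vanish.

The polynomial $Z_4$ is the restriction of $Y$ to $E\setminus\{o\}$. The correction in (2.3) is a sum of terms

$$-\frac12\Big(\frac1D+\frac1{D'}\Big)\,vv'\,[\mathfrak m,\bar{\mathfrak m}'],$$

where $\mathfrak m,\mathfrak m'$ are monomials of $F$, with coefficients $v,v'\in2\mathcal R$ and divisors $D,D'\in1+4\mathcal R$. Since $\frac12(1/D+1/D')\in\mathcal R$, all coefficients of the correction lie in $4\mathcal R$.

The three indices of $\mathfrak m$ are distinct, and two of them survive in each monomial of $[\mathfrak m,\bar{\mathfrak m}']$. So the coefficient of $|w_j|^4$ is unchanged. The projection $\Pi$ only replaces some of the $v(jk|lm)$ by $0$. $\square$

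From now on $Z$ denotes the resonant part of $q^{-1}\int|u|^{2q}$, where $\int$ is the mean over $\mathbb T^d$. Set

$$g=\frac{qp^2}2,\qquad\lambda=\frac{2q}p=2+\frac2p,\qquad E_s=\mathbb Z^d\setminus\{j_1,\dots,j_{s-1}\}.$$

**Lemma 2.3.** *The pivot $j_1$ is non-resonant for $Z$, with $c=1$ and $\mu_j=q$. Moreover*

$$Z^+=g\big(M^2+Y^{(2)}\big),\qquad M=\sum_{j\in E_2}|w_j|^2,$$

$$Y^{(2)}=-\frac12\sum|w_j|^4+2\sum_{(jk|lm)}w_jw_k\bar w_l\bar w_m-\lambda[F_0,\bar F_0],\qquad F_0=\sum_{(jk|lj_1)}w_jw_k\bar w_l .\tag{2.5}$$

*If $p$ is odd, $Y^{(2)}$ is dyadic.*

*Proof.* The binomial formula gives $c=1$, $\mu_j=q$, $F=qpF_0$ and

$$Z_4=\frac1q\binom q2^2\Big(2M^2-\sum|w_j|^4+4\sum_{(jk|lm)}w_jw_k\bar w_l\bar w_m\Big).$$

The two expressions in (2.2) equal $p$ and $2p$, and $\Pi$ is the identity. Since $q^{-1}\binom q2^2=g/2$ and $(qp)^2/p=g\lambda$, (2.3) gives (2.5).

The polynomial $[F_0,\bar F_0]$ has integer coefficients and no term $|w_j|^4$. If $p$ is odd, then $\lambda\in4\mathcal R$. $\square$

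### 2.4 Twist and transversality

For $2\le s<b$ let $Y^{(s+1)}=(Y^{(s)})^+$, with pivot $j_s$. For $2\le s\le b$ and $j\in E_{s+1}$, let $\mu^{(s)}_j$ be the coefficient of $|w_{j_s}|^2|w_j|^2$ in $Y^{(s)}$.

Let $V=(V_{st})_{2\le s,t\le b}$ be the symmetric matrix with $V_{ss}=-1$ and $V_{st}=\mu^{(s)}_{j_t}$ for $s<t$. For $j\notin S$ let $\mathbf v_j=(\mu_j^{(s)})_{2\le s\le b}$. With $\mathbf 1=(1,\dots,1)\in\mathbb R^{b-1}$, put

$$\mathcal A=\begin{pmatrix}p&qp\,\mathbf 1^T\\ qp\,\mathbf 1&g(2\,\mathbf 1\mathbf 1^T+V)\end{pmatrix},\qquad\mathbf m_j=\begin{pmatrix}qp\\ g(2\cdot\mathbf 1+\mathbf v_j)\end{pmatrix}.$$

These will be the derivatives of the tangential and normal frequencies with respect to the actions. For $m=1,2$ define

$$X_m=\Big\{(n,\mathbf k)\in\mathbb Z^b\times(\mathbb Z^d\setminus S)^m:\ \sum_in_i=-m\Big\}.$$

**Proposition 2.4.** *There is $p_0(b)$ such that the following holds under $(\natural)$. All the pivots above are non-resonant, the $\mathbf m_j$ take finitely many values, $\mathcal A$ is invertible, and*

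$$\inf_{(n,\mathbf k)\in X_m}\Big|\mathcal An+\sum_{i=1}^m\mathbf m_{k_i}\Big|>0,\qquad m=1,2.\tag{2.6}$$

*Proof.* We claim that it suffices to check (2.2) at each pivot, together with

$$\det V\ne0,\qquad\det\big(V+(2-\lambda)\mathbf 1\mathbf 1^T\big)\ne0,\qquad m-\mathbf 1\cdot V^{-1}\sum_{i=1}^m\mathbf v_{k_i}\ne0.\tag{2.7}$$

The Schur complement of the entry $p$ in $\mathcal A$ is $g(V+(2-\lambda)\mathbf 1\mathbf 1^T)$, so (2.7) makes $\mathcal A$ invertible. As the $\mathbf m_j$ take finitely many values, (2.6) can then fail only if one of the vectors in it is zero.

Write $n=(n_1,n')$. The first component of that vector is $pn_1+qp(\mathbf 1\cdot n'+m)=-p^2n_1$. If it vanishes, then $\mathbf 1\cdot n'=-m$, and the other components are $g(Vn'+\sum\mathbf v_{k_i})$. By the last condition in (2.7) they do not all vanish. This proves the claim.

(a) *$p$ odd.* By Lemmas 2.2 and 2.3 the pivots are non-resonant and all $Y^{(s)}$ are dyadic. Both determinants in (2.7) lie in $1+2\mathcal R$. The third number lies in $m+4\mathcal R$, which does not contain $0$ for $m=1,2$.

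(b) *$d=1$.* There are no rectangles. So $Y^{(s)}=-\frac12\sum|w_j|^4$, $V=-\mathrm{Id}$ and $\mathbf v_j=0$. The second matrix in (2.7) is negative definite because $\lambda>2$.

(c) *$p$ large.* Regard $\lambda$ in (2.5) as an indeterminate. Replace $\mathcal R$ by the ring $\tilde{\mathcal R}$ of those $f\in\mathbb Q(\lambda)$ which are regular at $0$ and satisfy $f(0)\in\mathcal R$. Then $\lambda\in4\tilde{\mathcal R}$, the elements of $1+2\tilde{\mathcal R}$ are units, and $0\notin2+4\tilde{\mathcal R}$. So the algebraic argument of (a) applies. It shows that the expressions in (2.2), for the pivots $j_s$ with $s\ge2$, and those in (2.7) are non-zero rational functions of $\lambda$.

Each coefficient in (2.3) involves a bounded number of terms. By induction, the coefficients of $Y^{(s)}$ lie in a finite subset of $\tilde{\mathcal R}$ which depends only on $s$, and not on $d$ or $S$.

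Consider these coefficients, the expressions in (2.2) and (2.7), and the expressions $\mu_j+\mu_k-\mu_l-\mu_m$. Those which are not identically zero have altogether finitely many zeros and poles, contained in a finite set that depends only on $b$. Choose $p_0(b)$ so that $2+2/p$ avoids this set for $p\ge p_0(b)$. Substituting $\lambda=2+2/p$ then commutes with the recursion (2.3), and (2.2), (2.7) hold. $\square$

*Remark.* For $p=2$ one has $\lambda=3$. Frequency shifts $\pm3$ and $\pm4$ can then both occur, and parity no longer excludes a divisor such as $1+3-4$. Proposition 2.4 is the only place where $(\natural)$ is used.

## 3. Extraction of parameters

### 3.1 The norms

We use variables $(\varphi,y,z,\bar z)$, where $\varphi\in\mathbb T^b$, $y\in\mathbb R^b$ and $z=(z_j)_{j\notin S}$. Hamiltonians also depend on a parameter $\xi$ in a closed set $O\subset[0,1]^b$. For a function of $\xi$, let $|\cdot|_O$ be its sup norm plus its Lipschitz constant on $O$. Write

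$$F=\sum F(n,\alpha,\mathbf k,\mathbf l)\,e^{-in\cdot\varphi}y^\alpha z_{k_1}\cdots z_{k_m}\bar z_{l_1}\cdots\bar z_{l_{m'}},$$

where the sum is over ordered tuples and the coefficients are symmetric in $\mathbf k$ and in $\mathbf l$. The *degree* of a term is $2|\alpha|+m+m'$. All Hamiltonians below are real and *gauge invariant*, meaning that $\sum n_i+m-m'=0$ in every term. Define

$$\|F\|_{\sigma,r}=\sum_{n,\alpha,m,m',\pi}e^{\sigma(|n|+|\pi|)}\,r^{2|\alpha|+m+m'-2}\sup_{\sum k_i-\sum l_i=\pi}|F(n,\alpha,\mathbf k,\mathbf l)|_O.\tag{3.1}$$

Let $\mathbb D(\sigma,r;\kappa)$ be the complex domain

$$|\operatorname{Im}\varphi|_\infty<\sigma,\qquad|y|_\infty<r^2,\qquad\|z\|_\kappa,\ \|\bar z\|_\kappa<r.$$

We measure vectors there by

$$|\varphi|/\sigma+|y|/r^2+(\|z\|_\kappa+\|\bar z\|_\kappa)/r.\tag{3.2}$$

**Lemma 3.1.** *There are $c,C>0$, depending only on $b$, with the following property. Let $0<\sigma,r\le1$, $\kappa\le\sigma$, $|t|\le1$ and $\|\chi\|_{\sigma,r}\le c\sigma$. The flow $\Phi^t$ of $\chi$ maps $\mathbb D(0.95\sigma,0.95r;\kappa)$ into $\mathbb D(\sigma,r;\kappa)$. It moves points by at most $C\sigma^{-1}\|\chi\|_{\sigma,r}$ in the norm (3.2), and*

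$$\|F\circ\Phi^t-F\|_{8\sigma/9,\,8r/9}\le C\sigma^{-1}\|\chi\|_{\sigma,r}\|F\|_{\sigma,r}.$$

*Proof.* In a term with given $\pi$, any one index is determined by the others. Its length is at most $|\pi|$ plus the sum of their lengths. Hence the vector field of $\chi$ is bounded by $C\sigma^{-1}\|\chi\|_{\sigma,r}$ on $\mathbb D(0.99\sigma,0.99r;\kappa)$. This gives the assertions on the flow.

For the same reason, in the bracket of two components of (3.1) the sum over the contracted index has at most one term. Each derivative costs a factor $|n|$ or a degree. So for $\frac12\le\beta<\beta'\le1$,

$$\|\{F,\chi\}\|_{\beta\sigma,\beta r}\le\frac{C}{\sigma(\beta'-\beta)(1-\beta)}\|F\|_{\beta'\sigma,\beta'r}\|\chi\|_{\sigma,r}.$$

Apply this $k$ times, with equal steps between $\beta'=17/18$ and $\beta=8/9$. The $k$-th term of the Lie series is then at most $(C\sigma^{-1}\|\chi\|_{\sigma,r})^k\|F\|_{\sigma,r}$. Summing in $k$ completes the proof. $\square$

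### 3.2 The initial Hamiltonian

Given $A_1,\dots,A_b\ge1$ and $\xi\in[0,1]^b$, put $I_k=A_k+\xi_k+y_k$. Let $\Psi^0(\varphi,y,z)$ be the sequence equal to $\sqrt{I_k}e^{-i\varphi_k}$ at $j_k$ and to $z_j$ at $j\notin S$. Set

$$\delta_1=\delta/\sqrt{A_1+1},\qquad\Lambda=\delta_1^{-2p}A_1^{1-p}.$$

**Proposition 3.2.** *Assume $(\natural)$. There are $C_0,\bar\sigma>0$ with the following property. For all $\varepsilon,\eta'>0$ one can choose $r\in(0,1)$ and $A_1\ge\dots\ge A_b=1$ such that, for all small $\delta$, there are symplectic maps $\Psi=\Psi_\xi$ satisfying (i) and (ii).*

*(i) $\Psi$ is real and holomorphic on $\mathbb D(1,6r;\kappa)$, and $\|\Psi-\Psi^0\|_\kappa\le\eta'$ there, for $0\le\kappa\le\bar\sigma$.*

*(ii) After the substitution $u=\delta_1\Psi$, and in the time $t/\Lambda$, the equation (1.1) has the Hamiltonian $\mathcal N_0+P_0$, where $\|P_0\|_{\bar\sigma,r}\le\varepsilon$ and*

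$$\mathcal N_0=\omega^{(0)}(\xi)\cdot y+\sum_{j\notin S}\Omega_j(\xi)|z_j|^2.$$

*The frequencies are affine in $\xi$, with*

$$\partial_\xi\omega^{(0)}=\mathcal A,\qquad\nabla_\xi\Omega_j=\mathbf m_j,\qquad|\omega^{(0)}|\le C_0\Lambda,\qquad|\Omega_j-\Lambda j^2|\le C_0\Lambda.\tag{3.3}$$

*Moreover $\Lambda\ge1$ and $\omega_k^{(0)}=\Lambda j_k^2+\mathcal O(A_1)$.*

*Proof.* The constants are chosen in the order $r,A_{b-1},\dots,A_1,\delta$. We write $o(1)$ for a holomorphic function whose sup norm can be made as small as we wish by the choices that follow that of $r$. We let $\xi$ vary in the complex $\frac14$-neighborhood of $[0,1]^b$.

Put $u=\delta_1v$. One Birkhoff step removes the non-resonant terms of $q^{-1}\int|v|^{2q}$. Its divisors are non-zero integers, so on any fixed ball the transformation is within $\mathcal O(\delta^{2p})$ of the identity. Since $4p\ge2p+2$, the Hamiltonian in the time $t/\Lambda$ becomes

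$$\Lambda\sum j^2|v_j|^2+A_1^{1-p}Z+\mathcal O(\delta^2).$$

Write the mode $j_b$ in polar coordinates. With $M_s=\sum_{j\in E_{s+1}}\mu_j^{(s)}|w_j|^2$ we have

$$Y^{(b)}=-\tfrac12I_b^2+I_bM_b+\mathcal O(r^3).$$

Now compose successively with the maps of Lemma 2.1 for $Y^{(b-1)},\dots,Y^{(2)},Z$, and finally with the Birkhoff map. When $A_s$ is chosen, the variables indexed by $E_{s+1}$ already range over a fixed bounded set, so the lemma applies. This defines $\Psi$ and proves (i).

By the last assertion of Lemma 2.1, the maps with pivots $j_1,\dots,j_b$ preserve $\sum j^2|v_j|^2$. Those with pivots after $j_1$ preserve $M$, and those with pivots after $j_s$ preserve $M_s$. Hence $A_1^{1-p}Z$ becomes

$$A_1^{1-p}\Big(\frac{I_1^q}q+qI_1^pM\Big)+g\Big(M^2+\sum_{s=2}^b\big(-\tfrac12I_s^2+I_sM_s\big)\Big)+\mathcal O(r^3)+o(1).$$

In $M$ and $M_s$ we now have $|w_{j_t}|^2=I_t$, and $w_j=z_j$ for $j\notin S$. The constant in $\mathcal O(r^3)$ does not depend on the $A_s$.

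With $J=I_1-A_1$, the first term equals

$$\text{const}+A_1(J+qM)+\tfrac p2J^2+qpJM+o(1).$$

Up to the errors, the Hamiltonian is therefore a polynomial of degree two in the $I_k$ and the $|z_j|^2$. Its Hessian in $I$ is $\mathcal A$, and its mixed derivatives are the $\mathbf m_j$. Let $\mathcal N_0$ be its part linear in $(y,|z_j|^2)$. The quadratic part is $\mathcal O(r^4)$, and we drop the part depending only on $\xi$. For small $\delta$ this gives the assertions on the frequencies, and $\sup|P_0|\le Cr^3$ on $\mathbb D(1,6r;0)$.

It remains to pass to the norm (3.1). Replace $\alpha_m(x)$ by $\alpha_m(x+x_0)$. The bound on $P_0$ is uniform, and $P_0$ is holomorphic in $x_0$, in a fixed strip $|\operatorname{Im}x_0|_\infty<\sigma_*$. Our maps do not depend on $x_0$, and they commute with translations and gauge transformations. So the replacement multiplies each coefficient of $P_0$ by $e^{-ix_0\cdot(\pi+\sum n_kj_k)}$. Cauchy estimates and polarization now give

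$$|P_0(n,\alpha,\mathbf k,\mathbf l)|_{[0,1]^b}\le Cr^3e^{m+m'}(6r)^{-2|\alpha|-m-m'}\,e^{-|n|-\sigma_*|\pi+\sum n_kj_k|}.$$

For a small $\bar\sigma$, depending only on $\sigma_*$ and $S$, summation yields $\|P_0\|_{\bar\sigma,r}\le Cr$. It suffices to take $r$ small. $\square$

## 4. The Green's function estimates

This section makes no excision of parameters. We show that for Diophantine $\omega$, a polynomial bound on the resolvent implies its off-diagonal decay. We need the following result.

**Lemma 4.1** (Bourgain [B2, Lemma 19.10]). *For every $d'$ there is $C(d')$ such that, for all large $B$, the lattice $\mathbb Z^{d'}$ has a partition into sets of diameter at most $B^{C(d')}$ with the following property: points $k,k'$ in different sets satisfy $|k-k'|+|k^2-k'^2|>B$.*

Let $m\in\{1,2\}$ and $d_*=b+2d$. A *box* is the intersection of $X_m$ with a product of finite intervals. Consider an operator $K=\mathcal D+T$ on $X_m$, where $\mathcal D$ is diagonal with real entries

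$$\mathcal D(n,\mathbf k)=n\cdot\omega+\Lambda\mathbf k^2+\mu(\mathbf k),\qquad\Lambda\ge1,\qquad|\omega|,\ |\mu(\mathbf k)|\le C_0'\Lambda.$$

Assume that $T$ is Hermitian, that its entries depend on $n,n'$ only through $n-n'$, and that

$$|T(x,x')|\le\mathfrak t(x-x'),\qquad\sum_h\mathfrak t(h)e^{|h|^{1/3}}\le\varepsilon_*.\tag{4.1}$$

We denote the restriction of $K$ to a set $Q$ by $K_Q$.

**Proposition 4.2.** *There is $\tau=\tau(b,d)>d_*$, and for each $\gamma>0$ there is $\varepsilon_*=\varepsilon_*(b,d,C_0',\gamma)>0$, with the following property. Let $N\ge2$, let $Q$ be a box of diameter at most $N$, and let $\theta\in\mathbb R$. Assume that*

*(a) $|(n-n')\cdot\omega|\ge\gamma|n-n'|^{-b-1}$ for all $(n,\mathbf k),(n',\mathbf k')\in Q$ with $n\ne n'$;*

*(b) $\operatorname{dist}(\theta,\operatorname{spec}K_Q)\ge N^{-\tau}$;*

*(c) $0<\sigma\le N^{-1/4}$ and $\sum_{|h|\le N}\mathfrak t(h)e^{\sigma|h|}\le\varepsilon_*$.*

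*Then*

$$|(K_Q-\theta)^{-1}(x,x')|\le N^{2\tau}e^{-0.99\sigma|x-x'|}.\tag{4.2}$$

*Proof.* Step (i) below produces a constant $C_1=C_1(b,d)\ge1$, which does not depend on $\tau$. Put $C_2=8C_1$ and $\tau=C_2(b+2)+d_*$.

Let $N_*$ be large and $\varepsilon_*=N_*^{-\tau}/4$. If $N\le N_*$, then $|\mathcal D-\theta|\ge\frac34N^{-\tau}$ on $Q$, and (4.2) follows from (c) and the Neumann series.

Let $N>N_*$, and assume by induction that the proposition holds at the scale $\ell=N^{1/C_2}$. For $x\in Q$ put

$$Q_x=\{x'\in Q:\ |x'-x|_\infty\le\ell/(2d_*)\}.$$

Call $x$ *good* if $\operatorname{dist}(\theta,\operatorname{spec}K_{Q_x})\ge\ell^{-\tau}$, and *bad* otherwise. By (4.1), hypothesis (c) holds at scale $\ell$ with the rate $\ell^{-2/3}$. So for good $x$, the matrix $G_x=(K_{Q_x}-\theta)^{-1}$ satisfies

$$|G_x(x,x')|\le\ell^{2\tau}e^{-0.99\,\ell^{-2/3}|x-x'|}.\tag{4.3}$$

(i) *The bad clusters are small.* Join two bad points when their distance is at most $2\ell$, and call the connected components *clusters*.

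If $x$ is bad, then $Q_x$ contains a point at which $|\mathcal D-\theta|\le1$. If $(n,\mathbf k)$ and $(n',\mathbf k')$ are associated in this way with two joined bad points, then

$$|\mathbf k-\mathbf k'|+|\mathbf k^2-\mathbf k'^2|\le C\ell\le\ell^2.$$

Apply Lemma 4.1 with $d'=md$ and $B=\ell^2$. It shows that at most $\ell^{C(d)}$ different $\mathbf k$ occur in a cluster.

Fix $\mathbf k$ and consider the bad points $x=(n,\mathbf k)$. After translation by $-n$, the box $Q_x$ has one of at most $\ell^{2b}$ shapes. The matrix $K_{Q_x}-n\cdot\omega$ depends only on the shape, and it has at most $\ell^{d_*}$ eigenvalues. Suppose that $n\ne n'$ are bad with the same shape and because of the same eigenvalue. Then

$$|(n-n')\cdot\omega|<2\ell^{-\tau}\le2N^{-b-2},$$

which contradicts (a). So there are at most $\ell^{2b+d_*}$ bad points with given $\mathbf k$. Hence every cluster has diameter at most $\ell^{C_1}$, for some $C_1(b,d)$.

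(ii) *The weight.* Put $\vartheta=0.99\sigma\le\ell^{-2C_1}$, and fix $x_0\in Q$. The $\ell$-neighborhoods of the clusters are disjoint. On each of them let $\rho$ be constant, equal to the value of $\vartheta|x-x_0|$ at one point of the cluster. Elsewhere let $\rho(x)=\vartheta|x-x_0|$. By (i),

$$\big|\rho(x)-\vartheta|x-x_0|\big|\le1,\qquad|\rho(x)-\rho(x')|\le2+\vartheta|x-x'|.\tag{4.4}$$

Put $\ell'=\ell/(4d_*)$. Hölder's inequality, (c) and (4.1) give

$$\sum_{\ell'\le|h|\le N}\mathfrak t(h)e^{\vartheta|h|}\le e^{-\ell'^{1/3}/100}.\tag{4.5}$$

(iii) *The weighted estimate.* Let $(K_Q-\theta)u=f$, and put $\tilde u=e^\rho u$, $\tilde f=e^\rho f$. Norms are in $\ell^2(Q)$. For good $x$,

$$u(x)=(G_xf)(x)-\sum_{x'\in Q_x,\ x''\in Q\setminus Q_x}G_x(x,x')T(x',x'')u(x'').$$

In the sum, $|x-x'|\ge\ell'$ or $|x'-x''|\ge\ell'$. By (4.3)–(4.5) and Schur's test,

$$\|1_{\rm good}\tilde u\|\le C\ell^{3\tau}\|\tilde f\|+e^{-\ell^{1/4}}\|\tilde u\|.\tag{4.6}$$

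On the other hand,

$$(K_Q-\theta)\tilde u=\tilde f-W\tilde u,\qquad W=e^\rho T_Qe^{-\rho}-T_Q .$$

We have $\|W\|\le1$ by (c) and (4.4). If $x'$ is bad and $|x-x'|\le\ell$, then $W(x,x')=0$. So $\|W1_{\rm bad}\|\le e^{-\ell^{1/4}}$ by (4.5). Now (b) and (4.6) give

$$\|\tilde u\|\le N^\tau\big(C\ell^{3\tau}\|\tilde f\|+2e^{-\ell^{1/4}}\|\tilde u\|\big).$$

Since $C_2\ge8$ and $N$ is large, $\|\tilde u\|\le CN^{11\tau/8}\|\tilde f\|$. Take for $f$ the unit vector at $x_0$ and use (4.4). This gives (4.2). $\square$

## 5. The Newton scheme

Fix $\mathcal A$ and $\mathbf m_j$ as in Proposition 2.4, the constant $C_0$, and $\eta_1>0$. Below, $L_0$ is large in terms of these data only. In particular it does not depend on $\Lambda$ or $r_0$. Set

$$L_\nu=(5/4)^\nu L_0,\qquad\varepsilon_\nu=e^{-L_\nu},\qquad\sigma_\nu=1/L_\nu,\qquad N_\nu=L_\nu^3,\qquad r_{\nu+1}=\varepsilon_\nu^{1/3}r_\nu .$$

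The normal forms are

$$\mathcal N_\nu=\omega^{(\nu)}\cdot y+\sum_j\Omega_j|z_j|^2+B_\nu,\qquad B_\nu=\sum B_\nu(n,j,k)e^{-in\cdot\varphi}z_j\bar z_k,\qquad B_0=0.$$

**Proposition 5.1.** *Let $\Lambda\ge1$ and $0<r_0\le1$. Assume (3.3) and $\|P_0\|_{\sigma_0,r_0}\le\varepsilon_0$. There are closed sets $[0,1]^b=O_0\supset O_1\supset\cdots$ with $\operatorname{meas}\bigcap O_\nu\ge1-\eta_1$, Hamiltonians $\mathcal N_\nu+P_\nu$ on $O_\nu$, and functions $\chi_\nu$ on $O_{\nu+1}$ with time one maps $\Phi_\nu$, such that*

*(Hi) $\|P_\nu\|_{\sigma_\nu,r_\nu}\le\varepsilon_\nu$;*

*(Hii) $(\mathcal N_\nu+P_\nu)\circ\Phi_\nu=\mathcal N_{\nu+1}+P_{\nu+1}$, up to a function of $\xi$;*

*(Hiii) $\chi_\nu$ and $\mathcal N_{\nu+1}-\mathcal N_\nu$ have norms at most $\varepsilon_\nu^{0.99}$ at $(0.9\sigma_\nu,0.9r_\nu)$.*

The proof is by induction and occupies this section. Suppose that $\mathcal N_\nu+P_\nu$ has been constructed. We omit the index $\nu$ when there is no ambiguity.

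### 5.1 The linear operators

Let $m\in\{1,2\}$ and $F=\sum_{X_m}f(n,\mathbf k)e^{-in\cdot\varphi}z_{k_1}\cdots z_{k_m}$. The coefficients of $\{F,\mathcal N_\nu\}$ are $-iK^{(\nu)}f$, where $K^{(\nu)}=\mathcal D+T$ and

$$\mathcal D(n,\mathbf k)=n\cdot\omega^{(\nu)}+\sum_i\Omega_{k_i}.$$

For $m=1$ the operator $T$ is given by

$$(Tf)(n,j)=\sum_{n',k}B_\nu(n-n',j,k)f(n',k).$$

For $m=2$ it is the sum of the corresponding operators acting on $k_1$ and on $k_2$. It is Hermitian because $B_\nu$ is real.

Let $\mathfrak t(h)=\sup_{x-x'=h}|T(x,x')|_{O_\nu}$. Use (Hiii) at the previous steps, and the inequality $|h|^{1/3}\le0.9|h|/L_\mu+\sqrt{L_\mu}$. This gives

$$\sum_h\mathfrak t(h)\big(e^{\sigma_\nu|h|}+e^{|h|^{1/3}}\big)\le\varepsilon_0^{1/2},\qquad|\omega^{(\nu)}-\omega^{(0)}|_{O_\nu}\le\varepsilon_0^{1/2}.\tag{5.1}$$

Thus $K^{(\nu)}$ is an operator of the type considered in sect. 4.

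### 5.2 The excisions

Let $Q_\nu=\{x\in X_m:|x|_\infty\le N_\nu\}$. For each coordinate $x_i$ of $x=(n,\mathbf k)$ and each sign, let

$$Q_\nu^{i,\pm}=\{x\in Q_\nu:\ \pm x_i\ge N_\nu/4\}.$$

Put $N_{-1}=0$. Define $O_{\nu+1}$ as the set of $\xi\in O_\nu$ such that

$$|n\cdot\omega^{(\nu)}|\ge2\gamma|n|^{-b-1}\qquad\text{for }2N_{\nu-1}<|n|_\infty\le2N_\nu,\tag{5.2}$$

and such that, for $m=1,2$,

$$\begin{aligned}&\operatorname{dist}\big(0,\operatorname{spec}K^{(0)}_{Q_0}\big)\ge N_0^{-\tau}&&\text{if }\nu=0,\\&\operatorname{dist}\big(0,\operatorname{spec}K^{(\nu)}_{Q_\nu^{i,\pm}}\big)\ge2N_\nu^{-\tau}\ \text{ for all }i,\pm&&\text{if }\nu\ge1.\end{aligned}\tag{5.3}$$

**Lemma 5.2.** *If $\gamma$ is small and then $L_0$ is large, the total measure removed is at most $\eta_1$.*

*Proof.* Let $e_i$ be the unit vectors of $\mathbb R^b$, and suppose $|n_i|=|n|_\infty$. By (5.1), the function $n\cdot\omega^{(\nu)}$ is monotone on each line of direction $\mathcal A^{-1}e_i$, with difference quotients at least $|n|_\infty/2$ in absolute value. So (5.2) removes altogether a measure at most $C\gamma\sum_{n\ne0}|n|^{-b-2}$. Fix $\gamma$ so that this is at most $\eta_1/2$.

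The operator $K^{(0)}$ is diagonal. Its entries are affine in $\xi$, and their gradients are bounded below by (2.6). So (5.3) removes at most $CN_0^{d_*-\tau}$ for $\nu=0$.

Let $\nu\ge1$. If $x_i$ is a coordinate of $\mathbf k$, then $\mathcal D\ge\Lambda(N^2/16-CN)\ge2$ on $Q_\nu^{i,\pm}$, and nothing is removed.

Suppose that $x_i=n_i$, and that $\xi$ and $\xi'=\xi+t\mathcal A^{-1}e_i$ lie in $O_\nu$, with $t>0$. By (3.3) and (5.1), we have on $Q_\nu^{i,\pm}$, in the sense of Hermitian matrices,

$$\pm\big(K(\xi')-K(\xi)\big)\ge t\big(N/4-C-CN\varepsilon_0^{1/2}\big)\ge t.$$

By the min-max principle, the same inequality holds for each ordered eigenvalue. There are at most $CN^{d_*}$ eigenvalues, so the measure removed is at most $CN_\nu^{d_*-\tau}$. The sum over $\nu$ is small, since $\tau>d_*$. $\square$

**Lemma 5.3.** *On $O_{\nu+1}$ we have*

$$|n\cdot\omega^{(\nu)}|\ge\gamma|n|^{-b-1}\quad(0<|n|_\infty\le2N_\nu),\qquad\operatorname{dist}\big(0,\operatorname{spec}K^{(\nu)}_{Q_\nu}\big)\ge N_\nu^{-\tau},\tag{5.4}$$

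*and*

$$\big|(K^{(\nu)}_{Q_\nu})^{-1}(x,x')\big|_{O_{\nu+1}}\le N_\nu^Ce^{-0.99\sigma_\nu|x-x'|}.\tag{5.5}$$

*Proof.* The first bound follows from (5.2) at the steps $\mu\le\nu$, because $|\omega^{(\nu)}-\omega^{(\mu)}|\le2\varepsilon_\mu^{0.99}$. Together with (5.1) and $\sigma=N^{-1/3}$, it gives hypotheses (a) and (c) of Proposition 4.2 for all boxes in $Q_\nu$, at the scale $2d_*N$.

The second bound is (5.3) when $\nu=0$. Let $\nu\ge1$, and suppose that $K_{Q_\nu}u=\theta u$ with $\|u\|=1$ and $|\theta|<N^{-\tau}$.

Let $\pm x_i>N/2$ and $Q'=Q_\nu^{i,\pm}$. Then

$$u(x)=-\sum_{x'\in Q',\ x''\in Q_\nu\setminus Q'}(K_{Q'}-\theta)^{-1}(x,x')\,T(x',x'')\,u(x'').$$

Here $|x-x''|\ge N/4$. By (5.3), Proposition 4.2 applies to $Q'$, and we get

$$|u(x)|\le N^Ce^{-0.99\sigma N/4}\le e^{-L^2/5}.$$

Since $N_{\nu-1}=0.512N>N/2$, the restriction $u'$ of $u$ to $Q_{\nu-1}$ satisfies $\|u-u'\|\le e^{-L}$. Using (5.4) at step $\nu-1$, we obtain

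$$(1-e^{-L})N_{\nu-1}^{-\tau}\le\big\|K^{(\nu-1)}_{Q_{\nu-1}}u'\big\|\le N^{-\tau}+e^{-L}+CN\varepsilon_{\nu-1}^{0.99}.$$

This is false for large $L_0$, which proves (5.4).

Proposition 4.2 now gives the sup bound in (5.5). The Lipschitz bound follows from the identity $G(\xi)-G(\xi')=G(\xi)(K(\xi')-K(\xi))G(\xi')$ for $G=K_{Q_\nu}^{-1}$. $\square$

### 5.3 The homological equation

For a function $f$ on $X_m$, depending on $\xi\in O=O_{\nu+1}$, put

$$|f|_\sigma=\sum_{n,\pi}e^{\sigma(|n|+|\pi|)}\sup_{\sum k_i=\pi}|f(n,\mathbf k)|_O,\qquad\langle f\rangle_\sigma=\sum_xe^{\sigma|x|}|f(x)|_O .$$

The first norm is the one in (3.1), and it is bounded by the second. By (5.1), $T$ has norm at most $\frac12$ for both, at every width up to $\sigma_\nu$.

When $m=2$, a function with finite $|f|_\sigma$ need not decay as $\mathbf k\to\infty$. So large $\mathbf k$ must be treated separately.

**Lemma 5.4.** *For every $\psi$ on $X_m$ with $|\psi|_\sigma<\infty$ there is $f$ such that*

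$$|f|_{0.95\sigma}\le e^{L^{4/5}}|\psi|_\sigma,\qquad|Kf-\psi|_{0.95\sigma}\le e^{-3L}|\psi|_\sigma .$$

*Proof.* Let $\mathcal F=\{|n|_\infty\le N,\ |\mathbf k|_\infty>L^{7/4}\}$. On $\mathcal F$ we have $\mathcal D\ge\frac12L^{7/2}$, and the Lipschitz constant of $\mathcal D$ is at most $CN$. So $|\mathcal D^{-1}|_O\le1$ there. The Neumann series gives $f_1$, supported in $\mathcal F$, with $Kf_1=\psi$ on $\mathcal F$ and $|f_1|_\sigma\le2|\psi|_\sigma$.

The function $\psi-Kf_1$ vanishes on $\mathcal F$ and equals $\psi-Tf_1$ elsewhere. Write it as $\psi_2+\psi_3$, where $\psi_3$ is the part with $|n|_\infty>N$. Then

$$|\psi_3|_{0.95\sigma}\le2e^{-0.05L^2}|\psi|_\sigma.$$

The function $\psi_2$ is supported in $Q_\nu\cap\{|\mathbf k|_\infty\le L^{7/4}\}$. Hence

$$\langle\psi_2\rangle_\sigma\le L^Ce^{2dL^{3/4}}|\psi|_\sigma.$$

Let $f_2=K_{Q_\nu}^{-1}\psi_2$, extended by zero. By (5.5), $\langle f_2\rangle_{0.99\sigma}\le N^C\langle\psi_2\rangle_\sigma$.

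Take $f=f_1+f_2$. Then

$$\psi-Kf=\psi_3-1_{X_m\setminus Q_\nu}Tf_2.$$

At width $0.95\sigma$ the last term has norm at most $e^{-0.04L^2}\langle f_2\rangle_{0.99\sigma}$. Both estimates follow. $\square$

### 5.4 Proof of Proposition 5.1

Split $P=P_{\le2}+P_{\ge3}$ according to degree. We define $\chi$ as follows.

- For the terms of $P_{\le2}$ that do not contain $z,\bar z$, multiply the coefficients with $0<|n|_\infty\le N$ by $i/(n\cdot\omega^{(\nu)})$, and discard the others. Call the result $\chi^0(\varphi)+\chi^1(\varphi)\cdot y$.
- For the terms in $z$ and in $zz$, with coefficients $\psi$, take the coefficients $if$, where $f$ is given by Lemma 5.4 and symmetrized in $\mathbf k$.
- For the terms in $\bar z$ and in $\bar z\bar z$, take the complex conjugates.

Then $\chi$ is real and gauge invariant, and

$$\{\mathcal N_\nu,\chi\}+P_{\le2}=\text{const}+\hat{\mathcal N}+\mathcal E.$$

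Here $\hat{\mathcal N}$ is the sum of three terms: the mean in $\varphi$ of the term of $P_{\le 2}$ linear in $y$, the $z\bar z$ term of $P_{\le 2}$, and $\chi^1\cdot\partial_\varphi B_\nu$. The last one is again of type $z\bar z$. We set $\mathcal N_{\nu+1}=\mathcal N_\nu+\hat{\mathcal N}$. The term $\mathcal E$ collects the truncation errors.

By (5.4) and Lemma 5.4, the functions $\chi$, $\hat{\mathcal N}$ and $\{\mathcal N_\nu,\chi\}$ have norms at most $L^Ce^{L^{4/5}}\varepsilon\le\varepsilon^{0.99}$ at $(0.9\sigma,0.9r)$. The norm of $\mathcal E$ there is at most $\varepsilon^2$. This proves (Hiii).

The identity (Hii) holds with

$$P_{\nu+1}=P_{\ge3}+\mathcal E+(P\circ\Phi^1-P)+\int_0^1\big(\{\mathcal N_\nu,\chi\}\circ\Phi^t-\{\mathcal N_\nu,\chi\}\big)\,dt.$$

By Lemma 3.1, the last three terms have total norm at most $\varepsilon^{1.97}$ at $(0.8\sigma,0.8r)$. Passing to the radius $r_{\nu+1}=\varepsilon^{1/3}r$ multiplies this by at most $\varepsilon^{-2/3}$. It multiplies the norm of $P_{\ge3}$ by at most $\varepsilon^{1/3}$. Since $\sigma_{\nu+1}=0.8\sigma$,

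$$\|P_{\nu+1}\|_{\sigma_{\nu+1},r_{\nu+1}}\le\varepsilon^{4/3}+\varepsilon^{1.3}\le\varepsilon^{5/4}=\varepsilon_{\nu+1}.$$

This is (Hi) at step $\nu+1$. The measure estimate is Lemma 5.2. $\square$

## 6. Proof of the Theorem

### 6.1 Convergence and conclusion

Take $\eta_1=2^{-b}\eta$, and a large $L_0\ge\max(2,1/\bar\sigma)$ for which Proposition 5.1 holds. Apply Proposition 3.2 with $\varepsilon=\varepsilon_0$ and a small $\eta'$, and put $r_0=r$. Fix a small $\delta$ and $\xi\in O_\infty=\bigcap O_\nu$.

(i) *Convergence.* Let $\|\cdot\|_{(\nu)}$ be the norm (3.2) at $(\sigma_\nu,r_\nu)$. These norms increase with $\nu$.

For $\kappa\le\sigma_{\nu+1}$, the map $\Phi_\nu$ sends $\mathbb D(\sigma_{\nu+1},r_{\nu+1};\kappa)$ into $\mathbb D(\sigma_\nu,r_\nu;\kappa)$. By Lemma 3.1 and Cauchy estimates, both $\Phi_\nu-\mathrm{id}$ and $D\Phi_\nu-\mathrm{Id}$ are bounded there by $\varepsilon_\nu^{0.9}$ in $\|\cdot\|_{(\nu)}$. Hence $\Phi_0\circ\dots\circ\Phi_{\nu-1}$ has Lipschitz constant at most $2$ from $\|\cdot\|_{(\nu)}$ to $\|\cdot\|_{(0)}$.

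The embeddings $\Gamma_\nu(\varphi)=\Phi_0\circ\dots\circ\Phi_{\nu-1}(\varphi,0,0)$ therefore satisfy

$$\|\Gamma_{\nu+1}-\Gamma_\nu\|_{(0)}\le2\varepsilon_\nu^{0.9}\qquad\text{for }|\operatorname{Im}\varphi|_\infty<\sigma_{\nu+1},\ \ \kappa=\sigma_{\nu+1}.\tag{6.1}$$

So the Fourier coefficients of this difference are at most $2\varepsilon_\nu^{0.9}e^{-\sigma_{\nu+1}(|n|+|j|)}$. We also have

$$\sum_{x\in\mathbb Z^{b+d}}e^{|x|^{1/3}-\sigma_{\nu+1}|x|}\le e^{L_\nu^{2/3}}.$$

It follows that $\Gamma_\nu$ converges in the Gevrey norm to

$$\Gamma(\varphi)=\big(\varphi+h(\varphi),\,y(\varphi),\,z(\varphi)\big),\qquad\|h\|_G+\|y\|_G+\|z\|_G\le\varepsilon_0^{1/2}.$$

The frequencies $\omega^{(\nu)}$ converge to a vector $\omega^{(\infty)}$. It is Diophantine by (5.4), and bi-Lipschitz in $\xi$ by (3.3) and (5.1).

(ii) *The form of the solution.* Put $U=\Psi\circ\Gamma$, viewed as a function on $\mathbb T^{b+d}$. Then

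$$U=\sum_k\sqrt{A_k+\xi_k}\,(1+\rho_k)\,e^{-i\varphi_k}e^{ij_k\cdot x}+z+(\Psi-\Psi^0)\circ\Gamma,$$

where

$$1+\rho_k=\Big(1+\frac{y_k}{A_k+\xi_k}\Big)^{1/2}e^{-ih_k}.$$

The algebra property gives $\|\rho_k\|_G\le C\varepsilon_0^{1/2}$.

By Proposition 3.2 (i), the Gevrey norm of $(\Psi-\Psi^0)\circ\Gamma_0$ is at most $C\eta'$. By Cauchy estimates, $\Psi-\Psi^0$ has Lipschitz constant at most $C\eta'$ with respect to $\|\cdot\|_{(0)}$ on $\mathbb D(\sigma_0,r_0;\kappa)$. Summing the increments by means of (6.1), we get $\|(\Psi-\Psi^0)\circ\Gamma\|_G\le C\eta'$.

We take $L_0$ so large and $\eta'$ so small that $C(\varepsilon_0^{1/2}+\eta')\le\eta$.

(iii) *The equation.* Let $\Theta_\nu=\Psi\circ\Phi_0\circ\dots\circ\Phi_{\nu-1}$. We work with $\kappa=\sigma_\nu>0$, so that the full Hamiltonian is a holomorphic function.

The error of a curve in Hamilton's equations is a covector: the contraction of its velocity with the symplectic form, minus the differential of the Hamiltonian. For the curve $t\mapsto(\varphi+\omega^{(\nu)}t,0,0)$ and the Hamiltonian $\mathcal N_\nu+P_\nu$, this error is $-dP_\nu$. Its norm dual to $\|\cdot\|_{(\nu)}$ is at most $Cr_\nu^2\varepsilon_\nu$.

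Since $\Theta_\nu$ is symplectic, the error of the image curve is $-dP_\nu\circ(D\Theta_\nu)^{-1}$. By (i), the norm of $(D\Theta_\nu)^{-1}$ from $\ell_\kappa\times\ell_\kappa$ to $\|\cdot\|_{(\nu)}$ is at most $C'(r_0/r_\nu)^2$, where $C'$ depends on $\Psi$ but not on $\nu$. So the error in the equation for each fixed Fourier mode tends to zero.

Now $\Psi\circ\Gamma_\nu\to U$ in the Gevrey norm, and we may pass to the limit. Therefore

$$u(t,x)=\delta_1U(\omega t,x),\qquad\omega=\omega^{(\infty)}/\Lambda,$$

solves (1.1). Since $A_1/\Lambda\le\delta^{2p}$, we have $\omega_k=j_k^2+\mathcal O(\delta^{2p})$.

(iv) *The amplitudes.* Put $a_k=\delta_1\sqrt{A_k+\xi_k}$. Then $\min a_k\ge\delta_1$, so (ii) gives the stated bounds on $\rho_k$ and $R$.

The map $\xi\mapsto a$ is a diffeomorphism of $[0,1]^b$ onto $\delta\mathcal B$, where

$$\mathcal B=(A_1+1)^{-1/2}\prod_{k=1}^b\big[\sqrt{A_k},\sqrt{A_k+1}\,\big].$$

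This box does not depend on $\delta$. The Jacobian of the map varies by a factor of at most $2^{b/2}$. So the image $\mathcal G$ of $O_\infty$ has relative measure at least $1-\eta$ in $\delta\mathcal B$. The Theorem is proved. $\square$

### 6.2 Proof of Proposition 1.1

Suppose that $u$ is a solution which stays within $\eta\delta$ of $u_*=\sum a_ke^{-i\omega_kt}e^{ij_k\cdot x}$. The function $f(t)=e^{ij^2t}\hat u(t,j)$ satisfies $|f|\le\eta\delta$ and

$$if'=e^{ij^2t}\,\widehat{|u_*|^{2p}u_*}(t,j)+\mathcal O\big((\eta+\delta^2)\delta^{2p+1}\big).$$

The first term on the right is a finite sum of terms $\beta e^{i\zeta t}$. In each, $(c\delta)^{2p+1}\le\beta\le\delta^{2p+1}$, and $\zeta$ is within $\mathcal O(\delta^{2p})$ of an integer. By assumption, this integer is zero for at least one term.

Integrate over $0\le t\le c'\delta^{-2p}$, with $c'$ small in terms of $C$ and $p$. The terms whose integer is zero have real part at least $\beta/2$ on this interval. The other terms contribute $\mathcal O(\delta^{2p+1})$ to the integral. Hence

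$$2\eta\ge c'\Big(\tfrac12c^{2p+1}-C'(\eta+\delta^2)\Big)-C'\delta^{2p}.$$

This is false for small $\eta$ and $\delta$. $\square$
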